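\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\Rb}{\overline R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

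\begin{document}

\title{Convergence of the Yamabe flow on manifolds with\\ constant mean curvature boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Yamabe flow on a compact manifold of dimension at least three and positive conformal type, keeping the mean curvature of the boundary equal to an arbitrary real constant. For every initial metric, the flow exists for all time and converges to a metric of constant scalar curvature. The same estimates settle the remaining cases of the Han--Li conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

On a closed manifold of dimension $n\geq3$, Hamilton's Yamabe flow deforms a metric inside its conformal class by $\pa_tg=-(R_g-\Rb_g)g$, where $R_g$ is the scalar curvature and $\Rb_g$ is its mean value. Its purpose is to produce the constant scalar curvature metrics found by Yamabe, Trudinger, Aubin and Schoen (see \cite{LP}). After work of Chow, Ye, and Schwetlick and Struwe, convergence for all initial data was obtained by Brendle \cite{B05,B07}, granted the positive mass theorem.

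Now let $(M^n,g_0)$, $n\geq 3$, be compact and connected, with nonempty boundary. We write $H_g$ for the trace of the second fundamental form of $\pa M$, positive for Euclidean balls. The conformal type of $M$ is the sign of Escobar's invariant \cite{E}
$$
Q(M)=\inf_{g\in[g_0]}\frac{\int_MR_g\,dv_g+2\int_{\pa M}H_g\,d\sigma_g}{\operatorname{Vol}(M,g)^{\frac{n-2}{n}}}.
$$
Given $c\in\R$, our subject is the flow
\begin{equation}\label{flow}
\begin{cases}
\pa_tg(t)=-(R_{g(t)}-\Rb_{g(t)})\,g(t)&\text{in }M,\\
H_{g(t)}=c&\text{on }\pa M.
\end{cases}
\end{equation}
For $c=0$ it was introduced by Brendle \cite{B02}, who proved convergence when $Q(M)\leq0$, and when $M$ is locally conformally flat with umbilic boundary. Almaraz and Sun treated general manifolds of positive type.

\begin{theorem}[\cite{AS}]\label{thm:AS}
Let $c=0$ and $Q(M)>0$, with $M$ not conformal to the hemisphere. Assume that the conformal blow-up of $M$ by the Green function has positive mass whenever the Weyl tensor and, for a boundary pole, the trace-free second fundamental form vanish to sufficiently high order at the pole. Then every solution of \eqref{flow} is global and converges to a metric of constant scalar curvature with minimal boundary.
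\end{theorem}

The mass hypothesis was then known for $n\leq7$ and for spin manifolds. It is now available in general (Theorem \ref{thm:pmt} below), so the case $c=0$ is complete. For $c\neq0$, flows of a related kind were studied for negative conformal type in \cite{CHS}, and the flow of scalar-flat metrics in \cite{A}. We know of no general convergence theorem for \eqref{flow} with $c\neq0$ and $Q(M)>0$, in any dimension. Our main result removes the restriction to minimal boundary.

\begin{theorem}\label{thm:main}
Let $n\geq3$, $Q(M)>0$ and $c\in\R$. For every smooth $g(0)\in[g_0]$ with $H_{g(0)}=c$, the solution of \eqref{flow} exists for all $t\geq0$. As $t\to\infty$ it converges in $C^\infty(M)$ to a metric with constant scalar curvature and boundary mean curvature $c$.
\end{theorem}

Han and Li \cite{HL1} conjectured that, when $Q(M)>0$, one can prescribe any positive constant scalar curvature together with any constant mean curvature. They proved this for locally conformally flat manifolds with umbilic boundary, and for $n\geq5$ when there is a nonumbilic point \cite{HL1,HL2}. Chen, Ruan and Sun \cite{CRS}, building on \cite{CS}, covered all cases except the one in which $n\geq8$, the boundary is umbilic, and the Weyl tensor vanishes on $\pa M$ but not on all of $M$. For compactness and noncompactness of the solutions see \cite{GKMW1,GKMW2}. The test functions needed for Theorem \ref{thm:main} give the full conjecture.

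\begin{theorem}\label{thm:HL}
Let $n\geq3$ and $Q(M)>0$. For all $\mu>0$ and $c\in\R$ there is $g\in[g_0]$ with $R_g=\mu$ and $H_g=c$.
\end{theorem}

Both results use the positive mass theorem, in the following form.

\begin{definition}\label{def:mass}
Let $\E$ be $\R^n$ or $\R^n_+=\{y_n\geq0\}$. A connected complete manifold $(N,g)$, possibly with boundary, is \emph{asymptotically flat of order $\tau$} if the complement of a compact set has coordinates $y\in\E$, $|y|>1$, in which $|\pa^l(g_{ab}-\delta_{ab})|=O(|y|^{-\tau-l})$ for $l\leq2$. If $\tau>\frac{n-2}2$, $R_g=0$ and $H_g=0$, its \emph{mass} is
$$
\mathfrak m=\lim_{r\to\infty}\Big\{\int_{\E\cap\{|y|=r\}}\sum_{a,b}(\pa_bg_{ab}-\pa_ag_{bb})\frac{y_a}{r}+\int_{\pa\E\cap\{|y|=r\}}\sum_{i<n}g_{ni}\frac{y_i}{r}\Big\}.
$$
\end{definition}

\begin{theorem}[Positive mass]\label{thm:pmt}
In this situation $\mathfrak m\geq0$, and $\mathfrak m=0$ only if $N$ is isometric to $\E$.
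\end{theorem}

Without boundary, this is due to Schoen and Yau for $n\leq7$ \cite{SY,S} and to Witten for spin manifolds \cite{W}. The general case is due to Brendle and Wang \cite{BW}; see \cite[Theorem 1.1]{KWW} for general decay and rigidity. Boundaries are handled by doubling \cite{ABL,Mi}, and the resulting statement is recorded in \cite[Section 2]{GKMW2}. Theorem \ref{thm:pmt} is our only use of these recent preprints. They are not needed if $n\leq7$ or $M$ is spin.

We follow Brendle's strategy \cite{B05} of proving a one-sided \L ojasiewicz inequality along sequences that may bubble. The competition between a local quadratic term and the mass comes from \cite{B07,BC}. The observation that the boundary lowers the energy of a nearby interior bubble is from \cite{AS}, and the interaction estimates go back to Bahri \cite{Ba}; see also \cite{JXZ}.

Three difficulties are specific to $c\neq0$. First, the limit of $\Rb$ has no a priori sign, so a boundary bubble may be any geodesic ball in any space form. We need the second variation of the Einstein--Hilbert action on such a ball to be negative, up to conformal changes and diffeomorphisms. The estimates in \cite{BC,CS} concern spherical caps no larger than a hemisphere. We treat all balls at once by attaching the rest of the space form (Proposition \ref{prop:stab}), a linearized relative of the gluing in \cite{Mi}. Second, $\Rb$ is no longer monotone and the energy does not determine it. We make it one of the variables in the \L ojasiewicz inequality and estimate the corresponding derivative by interpolation (Proposition \ref{prop:grad}). Third, for $c>0$ the maximum principle does not bound $R_g$ from below, and an integral argument takes its place.

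Section \ref{sec:prelim} contains long-time existence. The test functions are built and estimated in Section \ref{sec:test}, and Section \ref{sec:blow} applies them to bubbling sequences. Theorems \ref{thm:main} and \ref{thm:HL} are proved in Section \ref{sec:proof}. The two appendices deal with the second variation and the Green function.

\section{Preliminary results and long-time existence}\label{sec:prelim}

\begin{notation}
We set $a=\frac{4(n-1)}{n-2}$, $p=\frac{n+2}{n-2}$ and $q=\frac n{n-2}$, so that $2q=p+1$. The \emph{outward} unit normal is $\eta$ and the Euclidean metric is $g_e$. The letters $C$ and $\theta$ denote positive constants that may change from line to line, and $f\asymp f'$ means $\theta f\leq f'\leq Cf$.
\end{notation}

\begin{convention}
Since $Q(M)>0$, we may take $R_{g_0}>0$ and $H_{g_0}=0$ \cite[Lemma 1.1]{E}. Unless another metric is indicated, integrals and derivatives on $M$ refer to $g_0$. We give $H^1(M)$ the norm $\|u\|^2=\langle u,u\rangle=\int_M(a|\nabla u|^2+R_{g_0}u^2)$. Rescaling the metric, the time and $c$, we assume that $g(0)$ has volume one.
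\end{convention}

For $g=u^{\frac4{n-2}}g_0$ we have $R_g=u^{-p}(-a\Delta u+R_{g_0}u)$ and $2H_g=au^{-q}\pa_\eta u$. For $\mu\in\R$ and an arbitrary metric $g$, define
$$
\cS_\mu(g)=\int_M\Big(\frac{R_g}2-\frac\mu{p+1}\Big)dv_g+\int_{\pa M}\Big(H_g-\frac{2c}{q+1}\Big)d\sigma_g .
$$
On $[g_0]$ this action becomes
$$
J_\mu(u)=\frac12\|u\|^2-\frac\mu{p+1}\int_M|u|^{p+1}-\frac{2c}{q+1}\int_{\pa M}|u|^{q+1}.
$$
The second derivative of $J_\mu$ is uniformly continuous on bounded subsets of $H^1(M)$, and
\begin{equation}\label{Jprime}
J_\mu'(u)(uf)=\int_M(R_g-\mu)f\,dv_g+2\int_{\pa M}(H_g-c)f\,d\sigma_g .
\end{equation}
The trace embedding of $W^{1,1}(M)$ in $L^1(\pa M)$, applied to $|v|^{q+1}$, gives
\begin{equation}\label{trace}
\int_{\pa M}|v|^{q+1}\leq C\|v\|_{L^{p+1}(M)}^q\|v\|.
\end{equation}

The flow preserves the volume and is equivalent to
\begin{equation}\label{flow:u}
\tfrac4{n+2}\pa_tu^p=a\Delta u-R_{g_0}u+\Rb u^p\ \text{ in }M,\qquad a\,\pa_\eta u=2cu^q\ \text{ on }\pa M.
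\end{equation}
The nonlocal term $\Rb=(\|u\|^2-2c\int_{\pa M}u^{q+1})/\int_Mu^{p+1}$ is of lower order. Standard parabolic theory \cite{L} therefore gives a unique classical solution on a maximal interval $[0,T)$, smooth for $t>0$. Put
$$
\cE(t)=J_0(u(t)),\qquad Z(t)=\Big(\int_M(R-\Rb)^2dv_{g(t)}\Big)^{1/2}.
$$
By \eqref{Jprime},
\begin{equation}\label{energy}
\cE'(t)=-\tfrac{n-2}4Z(t)^2 .
\end{equation}
By \eqref{trace}, $\cE\geq\frac12\|u\|^2-C\|u\|$. Hence $\cE$, $\|u\|$, the area of $\pa M$ and $\Rb$ are bounded on $[0,T)$.

\begin{proposition}\label{prop:Rlow}
There is $C$ such that $R_{g(t)}\geq-C$ for all $t\in[0,T)$.
\end{proposition}

\begin{proof}
In this proof, norms $\|\cdot\|_s$ and the gradients inside them refer to $g=g(t)$. Let $\phi$ be a Lipschitz function that vanishes where $R>0$, and put $N=\|\nabla\phi\|_2+\|\phi\|_2$. By conformal covariance,
$\|u\phi\|^2\leq aN^2+2|c|\int_{\pa M}\phi^2d\sigma_g$. The $W^{1,1}$ trace embedding and the identity
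$d(u^{q+1}\phi^2)=u^q\phi\,[(q+1)d(u\phi)+(1-q)u\,d\phi]$ give
$\int_{\pa M}\phi^2d\sigma_g\leq C\|\phi\|_2(\|u\phi\|+\|\nabla\phi\|_2)$. Together these yield $\|u\phi\|\leq CN$. So, uniformly in $t$,
\begin{equation}\label{sob}
\|\phi\|_{p+1}\leq CN,\qquad\int_{\pa M}\phi^2d\sigma_g\leq C\|\phi\|_2N .
\end{equation}

Differentiating $R_g$, $H_g$ and $dv_g$ along the flow, we get
$$
\pa_tR=(n-1)\Delta_gR+R(R-\Rb),\qquad(n-1)\pa_{\eta_g}R=c(R-\Rb),\qquad\pa_tdv_g=-\tfrac n2(R-\Rb)dv_g.
$$
Fix $t_1\in(0,T)$ and $K>\sup|\Rb|$ such that $R\geq-K$ on $[0,t_1]$. Let $\psi=(-R-K)_+$. Where $\psi>0$ we have $|R|\geq\psi$ and $\psi\leq\Rb-R\leq\psi+2K$. For $s\geq n$, set $\phi=\psi^{s/2}$ and $y_s=\int_M\psi^sdv_g$. Then
\begin{align*}
y_s'&=-\tfrac{4(n-1)(s-1)}s\|\nabla\phi\|_2^2+sc\int_{\pa M}\psi^{s-1}(\Rb-R)\,d\sigma_g-\int_M\psi^{s-1}(\Rb-R)\big(s|R|-\tfrac n2\psi\big)dv_g\\
&\leq-\|\nabla\phi\|_2^2+Cs^2(1+y_s)-y_{s+1},
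\end{align*}
by \eqref{sob} and the area bound. Since $y_{n+1}\geq y_n^{1+1/n}$, the function $y_n$ is bounded.

We finish with the iteration of \cite{Al}. By \eqref{sob} and interpolation, $\|\phi\|_2^2\leq\vartheta\|\nabla\phi\|_2^2+C\vartheta^{-n/2}\|\phi\|_1^2$ for small $\vartheta>0$. Taking $\vartheta$ to be a small multiple of $s^{-2}$, we obtain $y_s'+y_s\leq Cs^{n+2}(1+y_{s/2}^2)$. As $y_s(t_1)=0$, the numbers $Y_s=\max\{1,\sup_ty_s\}$ satisfy $Y_s\leq Cs^{n+2}Y_{s/2}^2$. Thus $Y_s^{1/s}$ is bounded along $s=2^ln$, and $\psi$ is bounded.
\end{proof}

\begin{proposition}\label{prop:bounds}
If $\int_0^TZ\,dt<\infty$, then $u\asymp1$ on $M\times[0,T)$, and all derivatives of $u$ are bounded away from $t=0$. In particular, $T=\infty$ for every initial metric.
\end{proposition}

\begin{proof}
Since $\|\pa_tu^q\|_{L^2(M)}=\frac n4Z$, the family $\{u(t)\}$ is precompact in $L^{p+1}(M)$. By \eqref{trace} it is also precompact in $L^{q+1}(\pa M)$. So $\{u^{p-1}\}$ and $\{u^{q-1}\}$ are precompact in $L^{n/2}(M)$ and $L^{n-1}(\pa M)$, respectively. Hence, for every $\vartheta>0$,
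$$
\int_Mu^{p-1}\phi^2+\int_{\pa M}u^{q-1}\phi^2\leq\vartheta\|\phi\|^2+C_\vartheta\int_M\phi^2\qquad\text{for all $\phi$ and $t$.}
$$
Multiply \eqref{flow:u} by $u^s$, $s\geq1$, and use this inequality with $\phi=u^{(s+1)/2}$. The result is
$$
\frac d{dt}\int_Mu^{p+s}+2\int_Mu^{p+s}+\int_{\pa M}u^{q+s}\leq C_s\int_Mu^{1+s}\leq\int_Mu^{p+s}+C_s'.
$$
Therefore $\int_Mu^{p+s}$ and $\int_{t-1}^t\int_{\pa M}u^{q+s}$ are bounded for each $s$. Integrating \eqref{flow:u} in time, we see that $v=\int_{t-1}^tu$ solves a Neumann problem for $-a\Delta+R_{g_0}$ whose data are bounded in every $L^s$. So $v\leq C$. By Proposition \ref{prop:Rlow}, $\pa_t\log u\leq C$. This bounds $u$ for $t\leq1$, and it gives $u(t)\leq Cv\leq C$ for $t\geq1$.

Now $-a\Delta u+Cu\geq0$ and $a\pa_\eta u+Cu\geq0$. The weak Harnack inequality up to the boundary \cite[Appendix A]{AS} gives $\inf u\geq\theta\int_Mu\geq\theta(\sup u)^{-p}$. Thus \eqref{flow:u} is uniformly parabolic, and the H\"older and Schauder estimates for conormal problems \cite{L} bound all derivatives. If $T$ were finite, \eqref{energy} would give $\int_0^TZ\,dt<\infty$, and the solution would extend past $T$.
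\end{proof}

\section{The test functions}\label{sec:test}

\subsection{The models and some algebraic preliminaries}

Write $\mu=n(n-1)\kappa$ and $c=(n-1)\lambda$, and let $\E$ be $\R^n$ or $\R^n_+$. Consider
$$
P(z)=\alpha|z|^2+\beta\cdot z+\alpha',\qquad\alpha>0,\qquad4\alpha\alpha'-|\beta|^2=\kappa,
$$
with $\beta_n=\lambda$ if $\E=\R^n_+$. We collect $\alpha$ and the free components of $\beta$ in a parameter $\pi$. The pair $(\pi,\mu)$ is \emph{admissible} if $P>0$ on $\E$, which is an open condition. In that case $W=P^{-\frac{n-2}2}$ solves
\begin{equation}\label{eq:W}
-a\Delta W=\mu W^p\ \text{ in }\E,\qquad-a\,\pa_nW=2cW^q\ \text{ on }\pa\E.
\end{equation}
Every nonzero nonnegative solution in $\dot H^1(\E)$ is of this form \cite{CGS,LZ,CSF} (see \cite{Ch} for regularity). Changing $\pi$ amounts to a dilation and a translation of $\E$.

The metric $\bar g=P^{-2}g_e$ extends smoothly to $\Omega=\E\cup\{\infty\}$. If $\E=\R^n$, it is a round sphere. Otherwise it is a geodesic ball in the simply connected space form of curvature $\kappa$, and $\pa\Omega$ has principal curvatures $\lambda$. The map $f\mapsto Wf$ is an isomorphism from $H^1(\Omega)$ onto $\dot H^1(\E)$. The number $b(\mu)=\cS_\mu(\Omega,\bar g)$ is independent of $\pi$ and analytic in $\mu$.

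The metric $\bar g$ is critical for $\cS_\mu$ among all metrics on $\Omega$. Its Hessian $\cS''$ is a bounded form on symmetric tensors of class $H^1$ (see Appendix \ref{app:A}), and $\cS''(\cL_X\bar g,\cdot)=0$ whenever $X$ is tangent to $\pa\Omega$. Its value on $\frac4{n-2}f\bar g$ is
$$
\cB(f,f)=a\Big\{\int_\Omega(|\nabla f|^2-n\kappa f^2)\,dv_{\bar g}-\lambda\int_{\pa\Omega}f^2d\sigma_{\bar g}\Big\}.
$$

\begin{lemma}\label{lem:ker}
The kernel of $\cB$ is spanned by the components of $\pa_\pi\log W$. If $\Omega$ is a ball, then $\cB\geq0$ on functions with mean zero on each concentric sphere.
\end{lemma}

\begin{proof}
These components are linearly independent and lie in the kernel. For the sphere, the kernel is the first eigenspace, of dimension $n+1$. For a ball, write $\bar g=dr^2+s(r)^2g_{S^{n-1}}$. Then $s'^2+\kappa s^2=1$, and $\lambda=s'/s$ on $\pa\Omega$. If $f=s\varphi$ has zero spherical means, integration by parts gives
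$$
\cB(f,f)=a\int_\Omega\big(s^2(\pa_r\varphi)^2+|\nabla_{S^{n-1}}\varphi|^2-(n-1)\varphi^2\big)dv_{\bar g}\geq0,
$$
with equality on a space of dimension $n$. A radial element of the kernel is a multiple of $s'$. It must vanish, because $s''-\lambda s'=-1/s\neq0$ on $\pa\Omega$.
\end{proof}

For a tensor $h$, let $R'(h)$ and $H'(h)$ be the linearized curvatures. By \eqref{Jprime},
$$
e_h(f):=\cS''\big(h,\tfrac4{n-2}f\bar g\big)=\int_\Omega R'(h)f\,dv_{\bar g}+2\int_{\pa\Omega}H'(h)f\,d\sigma_{\bar g}.
$$
If $f\in\ker\cB$, then $f\bar g=\cL_X\bar g$ for some $X$ tangent to $\pa\Omega$, so $e_h(f)=0$. By the Fredholm alternative there is $f_h$ with $\cB(f_h,\cdot)=-e_h$. We define
$$
\cQ(h)=\cS''(h,h)-\cB(f_h,f_h).
$$
This is the critical value of $\cS''$ on $\{h+f\bar g:f\in H^1\}$. It does not change when we add to $h$ an element of
$$
\cT=\{f\bar g+\cL_X\bar g:\ f\in H^1,\ X\in H^2,\ X\text{ tangent to }\pa\Omega\}.
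$$
The next result is proved in Appendix \ref{app:A}.

\begin{proposition}\label{prop:stab}
For every model $(\Omega,\bar g)$ there is $\theta>0$ such that $\cQ(h)\leq-\theta\dist_{H^1}(h,\cT)^2$ for all $h\in H^1$.
\end{proposition}

Let $\cD X$ denote the trace-free part of the Lie derivative of the metric along $X$. As a field of endomorphisms it is conformally invariant. Since $n\geq3$, on a bounded connected Lipschitz domain of $\R^n$ we have the conformal Korn inequality
\begin{equation}\label{korn}
\inf_{\cD K=0}\|X-K\|_{H^{l+1}}\leq C\|\cD X\|_{H^l},\qquad l=0,1.
\end{equation}
See \cite{D} for $l=0$; the case $l=1$ follows by applying this to the derivatives of $X$.

Put $d=[\frac{n-2}2]$. Let $\cH=\sum_{j=1}^d\cH_j$, where $\cH_j$ is a symmetric trace-free matrix of homogeneous polynomials of degree $j$. We write $|\cH_j|$ for the norm of its coefficients, and assume that
\begin{equation}\label{gauge}
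\begin{cases}
\cH(y)y=0&\text{if }\E=\R^n,\\
\cH_{an}\equiv0\text{ for all $a$, and }\cH(y)y=0\text{ on }\pa\E&\text{if }\E=\R^n_+.
\end{cases}
\end{equation}
The following lemma is a variant of \cite[Proposition 2.3]{BC}.

\begin{lemma}\label{lem:alg}
Let $\Sigma=\E\cap\{1<|y|<2\}$. If $X\in H^1(\Sigma)$ is tangent to $\pa\E$, then $\sum_j|\cH_j|^2\leq C(n)\int_\Sigma|\cH-\cD X|^2dy$.
\end{lemma}

\begin{proof}
By \eqref{korn}, the tensors $\cD X$ form a closed subspace of $L^2$. As $\cH$ lies in a finite-dimensional space, it suffices to show that $\cH=\cD X$ implies $\cH=0$. The third derivatives of $X$ are linear combinations of the second derivatives of $\cD X$. So $X$ is a polynomial, and we may assume that it is homogeneous of degree $j+1$.

Let $\E=\R^n$; this part works for all $n\geq3$ and $j\geq1$. If $j=1$, then $\pa_l\cH_{ab}$ is symmetric in $a,b$ and antisymmetric in $b,l$, hence zero. If $j\geq2$, put $v=\frac1n\Div X$. The condition $\cH y=0$ reads $\nabla(X\cdot y)+jX=2vy$. Its inner product with $y$ and its divergence give
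$$
(j+1)X\cdot y=|y|^2v,\qquad\Delta(|y|^2v)=(j+1)\big(4-(j-2)(n-2)\big)v.
$$
On homogeneous polynomials of degree $j$, the operator $v\mapsto\Delta(|y|^2v)$ has eigenvalues $(2i+2)(n+2j-2i)$, $0\leq2i\leq j$. All of them exceed $4(j+1)$. So $v=0$, and then $X=0$.

Let $\E=\R^n_+$. We may assume $n\geq4$, since $d=0$ for $n=3$. The first case, in dimension $n-1$, shows that $X|_{\pa\E}$ is a conformal Killing field. Subtracting its conformal Killing extension, we arrange that $X=0$ on $\pa\E$. The equations $\cH_{an}=0$ read $\pa_nX_i=-\pa_iX_n$ for $i<n$, and $(n-1)\pa_nX_n=\sum_{i<n}\pa_iX_i$. Thus all normal derivatives of $X$ vanish on $\pa\E$, and $X=0$.
\end{proof}

\subsection{Definition of the test functions}

Fix a small $\delta_0>0$. If $x\in\pa M$, set $\E=\R^n_+$ and $\delta=\delta_0$. If $x\notin\pa M$, set $\E=\R^n$ and $\delta=\delta_0\dist(x,\pa M)$. We use conformal Fermi coordinates \cite[Proposition 3.1]{Ma} in the first case and conformal normal coordinates \cite{LP} in the second, both magnified by $\delta^{-1}$. This gives a metric
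$$
g_x=\delta^{-2}f_x^{\frac4{n-2}}g_0,\qquad f_x(x)=1,\qquad f_x\asymp1,
$$
and coordinates $y\in\E$, $|y|\leq4$, centered at $x$, in which $g_x=\exp(h)$. Here $h(0)=0$, and the Taylor polynomial $\cH$ of $h$ of degree $d$ is trace-free and satisfies \eqref{gauge}. All derivatives of $f_x$ on $M$, and of $h$ in the chart, are bounded uniformly in $x$.

\begin{notation}
Let $d_x=\dist_{g_0}(x,\cdot)$ and $r=d_x/\delta$, so that $r\asymp|y|$ in the chart. Put $\tau=\frac{n-2}2+\frac14$, and note that $d<\tau<\min\{d+1,n-2\}$. Define
$$
A(r)=\sum_{j=1}^d|\cH_j|r^j+r^\tau\ \text{ for }r\leq1,\qquad A(r)=A(1)\ \text{ for }r\geq1.
$$
Then $A(r)\leq C\min\{1,r^{3/4}\}$. Fix a radial cutoff $0\leq\chi\leq1$, with $\chi=1$ for $|y|\leq1$ and $\chi=0$ for $|y|\geq2$.
\end{notation}

Let $G$ be the Green function with pole $x$, normalized by $|y|^{n-2}G\to1$, for which $G^{\frac4{n-2}}g_x$ is scalar-flat with minimal boundary. Define $k$ by
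$$
G^{\frac4{n-2}}g_x=|y|^{-4}(g_e+k),
$$
and let $\mathring k$ be its trace-free part. By Appendix \ref{app:B}, we have $G\asymp r^{2-n}$ and $|dG|_{g_x}\leq Cr^{1-n}$ on $M$, and for $|y|\leq1$,
\begin{equation}\label{est:k}
|\pa^lk|\leq C_lA(|y|)|y|^{-l},\qquad|\mathring k-\cH|\leq C\big(A(|y|)^2+|y|^\tau\big).
\end{equation}

Let $(\pi,\mu)$ range over a compact set of admissible pairs. For small $\e>0$ we define the test function $U$ by
\begin{equation}\label{def:U}
g_U=U^{\frac4{n-2}}g_0=\Psi^{-2}G^{\frac4{n-2}}g_x,\qquad\Psi=\frac\alpha\e+\chi(y)\frac{\beta\cdot y+\alpha'\e}{|y|^2}.
\end{equation}
For $|y|\leq1$ we have $g_U=P_\e^{-2}(g_e+k)$, where $P_\e(y)=\e P(y/\e)$. Put $\ell=\delta\e$ and $\varrho=\ell+d_x$. Directly from the definition,
\begin{equation}\label{est:U}
U\asymp(\ell/\varrho^2)^{\frac{n-2}2},\qquad|\nabla\log U|\leq C\varrho^{-3/4}d_x^{-1/4},
\end{equation}
\begin{equation}\label{est:par}
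|\pa_{\pi,\mu}^l\log U|+\varrho\,|\nabla\pa_{\pi,\mu}^l\log U|\leq C_l\qquad(l\geq1).
\end{equation}

We measure the failure of $U$ to be a model by $\Theta$, where
$$
\omega(r)=\frac{\sqrt{\e r}}{\e+r},\qquad D=\sum_{j=1}^d|\cH_j|^2\int_0^1\omega^{2n-4}r^{2j}\,\frac{dr}r,\qquad\Theta=D+\e^{n-2}.
$$
Observe that $Ud_x^{\frac{n-2}2}\asymp\omega^{n-2}$, and that $\Theta\to0$ as $\e\to0$. Using $2d\leq n-2$ and $\omega^2\leq\e/r$, we find, as $\e\to0$,
\begin{equation}\label{facts1}
\e^{n-2}\sum_j|\cH_j|^2\leq o(1)D,\qquad\int_0^\rho\omega^{2n-4}r^{2\tau}\frac{dr}r\leq2\rho^{1/2}\e^{n-2}.
\end{equation}
Since $A$ and $\omega$ change by bounded factors on dyadic intervals, we also have
\begin{equation}\label{facts2}
\sup_r\,\omega^{2n-4}A^2\leq C\int_0^\infty\omega^{2n-4}A^2\,\frac{dr}r\leq C\Theta.
\end{equation}

\begin{lemma}\label{lem:err}
We have $J_\mu'(U)\phi=\int_ME\phi+\int_{\pa M}E'\phi$, where both $d_x^2|E|$ and $d_x|E'|$ are at most
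$$
C\,U\,A(r)\frac{\e}{\e+r}\leq C\e^{1/2}\,U\,\omega(r).
$$
\end{lemma}

\begin{proof}
Here $E=U^p(R_{g_U}-\mu)$ and $E'=2U^q(H_{g_U}-c)$. The pole contributes nothing, by \eqref{est:U}. Let $L_g=-a\Delta_g+R_g$, $B_g=a\pa_{\eta_g}+2H_g$ and $W_\e=P_\e^{-\frac{n-2}2}$. For $|y|\leq1$,
$$
W_\e^p(R_{g_U}-\mu)=(L_{g_e+k}-L_{g_e})W_\e,\qquad2W_\e^q(H_{g_U}-c)=(B_{g_e+k}-B_{g_e})W_\e.
$$
With \eqref{est:k}, this proves the estimate for $|y|\leq\e$. All four operators annihilate $|y|^{2-n}$. For $\e\leq|y|\leq1$ we may therefore replace $W_\e$ on the right by $W_\e-(\e/\alpha)^{\frac{n-2}2}|y|^{2-n}$, whose derivatives of order $l$ are $O(\e W_\e|y|^{-1-l})$. This gives the extra factor $\e/r$. On the rest of $M$ we have $d_x^2U^{p-1}+d_xU^{q-1}\leq C\e/r$. Moreover, $\e\Psi/\alpha-1$ is $O(\e)$ in $C^2$ for $1\leq|y|\leq2$ and vanishes farther out. The estimate follows there too.
\end{proof}

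\subsection{The energy estimate}

\begin{definition}
A \emph{concentrating sequence} is a sequence of test functions with $\e_\nu\to0$, whose centers $x_\nu$ lie all on $\pa M$ or all off $\pa M$, and such that $(\pi_\nu,\mu_\nu)$ converges to an admissible pair. The symbols $W$, $\Omega$, $\cB$, $\cQ$ then refer to the limit pair. A bounded sequence $\phi_\nu$ in $H^1(M)$ has \emph{profile} $f\in H^1(\Omega)$ if $\ell_\nu^{\frac{n-2}2}\phi_\nu(\e_\nu z)\rightharpoonup Wf$ in $H^1_{loc}(\E)$.
\end{definition}

Every bounded sequence has a subsequence with a profile, and $U_\nu$ has profile $1$. We usually omit the index $\nu$.

\begin{proposition}\label{prop:one}
(i) We have $\|J_\mu'(U)\|\leq C\Theta^{1/2}$ and $|J_\mu(U)-b(\mu)|\leq C\Theta$.

(ii) Every concentrating sequence has a subsequence for which there is $f_*\in H^1(\Omega)$ with the following two properties. Whenever $\phi_\nu$ has profile $f$,
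\begin{equation}\label{fstar}
\Theta^{-1/2}J_\mu'(U)\phi_\nu\to-\cB(f_*,f).
\end{equation}
Moreover,
$$
\Lambda:=\lim\frac{J_\mu(U)-b(\mu)}\Theta-\frac12\cB(f_*,f_*)<0,
$$
except possibly when $M$ is conformal to the hemisphere, $x_\nu\in\pa M$, and $\Theta/\e^{n-2}\to1$.
\end{proposition}

\begin{proof}
We identify $\{|y|\leq1\}$ with a subset of $\Omega$ through $y=\e z$.

\emph{Step 1: the gradient.} Consider a dyadic shell $\{r\asymp s\}$. By Lemma \ref{lem:err}, the $L^{\frac{2n}{n+2}}$ norm of $E$ and the $L^{\frac{2(n-1)}n}$ norm of $E'$ on this shell are at most
$$
C\omega(s)^{n-2}A(s)\frac\e{\e+s}\leq C\Theta^{1/2}\omega(s).
$$
Here we used \eqref{facts2}, which also gives $A(s)\leq A(\e)\leq C\Theta^{1/2}$ for $s\leq\e$. Summation over the shells proves the first estimate in (i). It also shows that the complement of $\{K^{-1}\leq|z|\leq K\}$ contributes at most $CK^{-1/2}\Theta^{1/2}$. On that annulus, $\Theta^{-1/2}(R_{g_U}-\mu)$ and $\Theta^{-1/2}(H_{g_U}-c)$ are bounded. Define
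$$
\tilde e(f)=\int_{|y|\leq1}(R_{g_U}-\mu)f\,dv_{g_U}+2\int_{\pa\E\cap\{|y|\leq1\}}(H_{g_U}-c)f\,d\sigma_{g_U}.
$$
By Rellich's theorem, a subsequence of $\Theta^{-1/2}\tilde e$ converges in the norm of $H^1(\Omega)^*$ to some $e$. The left side of \eqref{fstar} then tends to $e(f)$.

\emph{Step 2: comparison with a metric on $\Omega$.} Fix $0<\rho\leq\frac12$. Put $k_\rho=\chi(y/\rho)k$ and $g_\rho=P_\e^{-2}(g_e+k_\rho)$. This metric on $\Omega$ equals $g_U$ for $|y|\leq\rho$, and equals the model metric for $|y|\geq2\rho$. Let $\cM_\rho$ be the value of $\int R+2\int_{\pa\E}H$ on $\{\rho\leq|y|\leq2\rho\}$ for the metric $|y|^{-4}(g_e+k_\rho)$.

By Lemma \ref{lem:err} and \eqref{est:U}, the set $M\setminus\{|y|<\rho\}$ contributes $O_\rho(\e^{n-1})$ to $\cS_\mu(g_U)$. The set $\{|y|\geq2\rho\}$ contributes $O_\rho(\e^{n-1})$ to $\cS_\mu(g_\rho)$. On $\{\rho\leq|y|\leq2\rho\}$ we have $P_\e=\frac\alpha\e|y|^2(1+O_\rho(\e))$ in $C^2$. Hence
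\begin{equation}\label{cut}
J_\mu(U)=\cS_\mu(g_\rho)-\tfrac12(\e/\alpha)^{n-2}\cM_\rho+O_\rho(\e^{n-1}).
\end{equation}

Regard $k_\rho$ as a field of endomorphisms on $\Omega$. By \eqref{est:k} and \eqref{facts2}, $\|k_\rho\|^2_{H^1}\leq C\Theta$. When $\cS_\mu(g_\rho)$ is expanded in powers of $k_\rho$, the remainder of order $l=2,3$ is at most $C\int_0^{2\rho}\omega^{2n-4}A^l\,dr/r$. The linear term vanishes because the model is critical. (By \eqref{est:k}, the origin produces no boundary terms.) The case $l=2$, $\rho=\frac12$ completes the proof of (i). The case $l=3$, and the continuous dependence of $\cS''$ on $(\pi,\mu)$, give
\begin{equation}\label{taylor}
\cS_\mu(g_\rho)-b(\mu)=\tfrac12\cS''(k_\rho,k_\rho)+\big(O(\rho^{1/2})+o(1)\big)\Theta.
\end{equation}
From here on, constants are independent of $\rho$, and $o(1)$ refers to $\nu\to\infty$ with $\rho$ fixed.

\emph{Step 3: the quadratic term.} We compare $e_{k_\rho}$ with $\tilde e$, using the norms of Step 1. For $|y|\leq\rho$ their densities differ by terms at least quadratic in $k$. These have norm at most $C\omega^{n-2}A^2\leq C\Theta^{1/2}s^{3/4}$ on the shell $\{r\asymp s\}$. For $|y|\geq\rho$, the density of $\tilde e$ has norm $o(\Theta^{1/2})$. That of $e_{k_\rho}$ has norm at most $C\omega(\rho)^{n-2}A(\rho)\leq(C\rho^{1/4}+o(1))\Theta^{1/2}$, by \eqref{facts1}. Thus
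$$
\limsup\|\Theta^{-1/2}e_{k_\rho}-e\|\leq C\rho^{1/4}.
$$
Letting $\rho\to0$, we see that $e$ annihilates $\ker\cB$. So $e=-\cB(f_*,\cdot)$ for some $f_*$, which proves \eqref{fstar}. It also follows that
\begin{equation}\label{Qk}
\Theta^{-1}\cQ(k_\rho)=\Theta^{-1}\cS''(k_\rho,k_\rho)-\cB(f_*,f_*)+O(\rho^{1/4})+o(1).
\end{equation}

Hardy's inequality gives $\int_\E W^2|z|^{-2}|h'|^2dz\leq C\|h'\|^2_{H^1(\Omega)}$ for every field of endomorphisms $h'$. Taking trace-free parts, we obtain
$$
C\dist_{H^1}(k_\rho,\cT)^2\geq\inf_X\int_{|y|\leq\rho}\omega(|y|)^{2n-4}|\mathring k-\cD X|^2\frac{dy}{|y|^n},
$$
where $X$ is tangent to $\pa\E$. Replace $\mathring k$ by $\cH$ using \eqref{est:k}, and apply the rescaled Lemma \ref{lem:alg} on each dyadic shell. By \eqref{facts1} and \eqref{facts2}, the right side is at least $\theta D-(C\rho^{1/2}+o(1))\Theta$.

Pass to a subsequence such that $\e^{n-2}/\Theta\to t\in[0,1]$, the limit defining $\Lambda$ exists, and $k\to k_\infty$ in $C^2$ away from the origin. Then $\cM_\rho$ tends to the corresponding quantity $\cM_\rho^\infty$ for $k_\infty$. Proposition \ref{prop:stab} and \eqref{cut}--\eqref{Qk} yield
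\begin{equation}\label{Lambda}
\Lambda\leq-\theta(1-t)-\tfrac12\alpha^{2-n}\,t\,\cM_\rho^\infty+C\rho^{1/4}.
\end{equation}
If $t=0$, we are done.

\emph{Step 4: the mass.} Suppose $t>0$. Then $\cH\to0$ by \eqref{facts1}, so $|\pa^lk_\infty|\leq C|y|^{\tau-l}$. In the inverted coordinates $y/|y|^2$, the metric $|y|^{-4}(g_e+k_\infty)$ is a scalar-flat end with minimal boundary, asymptotically flat of order $\tau$. Let $\mathfrak m$ be its mass.

For a metric $g_e+\hat k$, the linear parts of $R$ and $2H$ are $\sum_{a,b}\pa_a(\pa_b\hat k_{ab}-\pa_a\hat k_{bb})$ and $\sum_{i<n}(2\pa_i\hat k_{ni}-\pa_n\hat k_{ii})$. In the inverted coordinates, the metric defining $\cM^\infty_\rho$ is Euclidean up to radius $1/(2\rho)$ and coincides with the end from radius $1/\rho$ on. By the divergence theorem, the linear parts add up to the expression in braces in Definition \ref{def:mass}, at radius $1/\rho$. The remaining terms contribute $O(\rho^{2\tau+2-n})=O(\rho^{1/2})$. So $\cM_\rho^\infty\to\mathfrak m$ as $\rho\to0$, and \eqref{Lambda} becomes
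$$
\Lambda\leq-\theta(1-t)-\tfrac12\alpha^{2-n}\,t\,\mathfrak m.
$$

If $\delta_\nu$ stays away from zero, we may assume that $x_\nu$, $g_{x_\nu}$, $G$ and the charts converge. Our end then belongs to $(M\setminus\{x_\infty\},G^{\frac4{n-2}}g_{x_\infty})$, which has nonempty boundary. By Theorem \ref{thm:pmt}, $\mathfrak m\geq0$, and equality forces $x_\nu\in\pa M$ and $M$ to be conformal to the hemisphere.

If $\delta_\nu\to0$, then $(M,g_{x_\nu},x_\nu)$ converges to a Euclidean half-space with an interior base point $0$. The limit of $G$ is harmonic away from $0$, satisfies the Neumann condition, and decays at infinity. By reflection it equals $|y|^{2-n}+|y-y^*|^{2-n}$, where $y^*$ is the mirror image of $0$. Hence $\mathfrak m$ is a positive multiple of $|y^*|^{2-n}$.
\end{proof}

\subsection{Further estimates}

Let $U_1,\dots,U_m$ be test functions with a common $\mu$ and with $\e_i\to0$. We allow one more function $U_0\asymp1$, with bounded gradient, such that $J_\mu'(U_0)\phi=\int_M\psi\phi$ for a bounded function $\psi$. Setting $\ell_0=1$ and choosing any $x_0$, we see that $U_0$ satisfies \eqref{est:U} as well. Define
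$$
L_{ij}=\ell_i+\ell_j+\dist(x_i,x_j),\qquad I_{ij}=\Big(\frac{\ell_i\ell_j}{L_{ij}^2}\Big)^{\frac{n-2}2},\qquad I=\sum_{i<j}I_{ij},\qquad V=\sum_iU_i.
$$

\begin{proposition}\label{prop:inter}
Suppose that $I\to0$. Then
$$
\Big\|J_\mu'(V)-\sum_iJ_\mu'(U_i)\Big\|\leq o(1)I^{1/2},\qquad\Big|J_\mu(V)-\sum_iJ_\mu(U_i)\Big|\leq CI.
$$
If $U_0$ is absent or $\sup|\psi|\to0$, then $J_\mu(V)-\sum_iJ_\mu(U_i)\leq-\theta I$ for large $\nu$.
\end{proposition}

\begin{proof}
Let $(\Sigma,s)$ be $(M,p+1)$ or $(\pa M,q+1)$, so that $\dim\Sigma=s\frac{n-2}2$. For $i\neq j$ and $1\leq t<s/2$, we claim that
\begin{equation}\label{bahri}
\int_{\Sigma\cap\{\varrho_j\geq L_{ij}/2\}}U_i^{s-t}U_j^t\leq CI_{ij}^t,\qquad
\int_{\Sigma\cap\{\varrho_j<L_{ij}/2\}}U_i^{s-t}U_j^t\leq CI_{ij}^t\Big(\frac{\ell_i}{L_{ij}}\Big)^{(s-2t)\frac{n-2}2}.
\end{equation}
On the first set, bound $U_j$ by its supremum and use $\int_\Sigma U_i^{s-t}\leq C\ell_i^{t(n-2)/2}$. On the second set $\varrho_i\geq L_{ij}/2$, so we bound $U_i$ by its supremum and integrate $U_j^t$. This proves \eqref{bahri}.

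Expanding at each point around the largest summand, we get, with $t=1+\frac1n$,
\begin{gather*}
\Big|V^{s-1}-\sum_iU_i^{s-1}\Big|^{\frac s{s-1}}\leq C\sum_{i\neq j}U_i^{s-1}U_j,\\
\Big|V^s-\sum_iU_i^s-s\sum_{i\neq j}U_i^{s-1}U_j\Big|\leq C\sum_{i\neq j}U_i^{s-t}U_j^t.
\end{gather*}
Since $\frac{s-1}s>\frac12$, the first line proves the gradient estimate. Label each unordered pair so that $\ell_i\leq\ell_j$. The second line gives
$$
J_\mu(V)-\sum_iJ_\mu(U_i)=\sum_{\text{pairs}}\Big\{J_\mu'(U_j)U_i-\mu\int_MU_i^pU_j-2c\int_{\pa M}U_i^qU_j\Big\}+o(I).
$$

Fix a pair. Then $\ell_i/L_{ij}\to0$, $\varrho_j(x_i)\asymp L_{ij}$ and $\ell_i^{\frac{n-2}2}U_j(x_i)\asymp I_{ij}$. By \eqref{bahri}, the set $\{\varrho_j<L_{ij}/2\}$ contributes $o(I_{ij})$ to the two integrals. On its complement $U_j/U_j(x_i)$ is bounded. By \eqref{est:U}, this quotient tends to $1$ on $\{d_{x_i}\leq K\ell_i\}$ for each $K$. So the two integrals, with their coefficients, add up to
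$$
\ell_i^{\frac{n-2}2}U_j(x_i)\Big(\mu\int_\E W_i^p+2c\int_{\pa\E}W_i^q+o(1)\Big).
$$
By \eqref{eq:W}, the main term in parentheses is the flux of $-a\nabla W_i$ at infinity, namely $a(n-2)\alpha_i^{1-n/2}|S^{n-1}\cap\E|$. It is positive whatever the signs of $\mu$ and $c$.

It remains to estimate $J_\mu'(U_j)U_i$, for which we use $U_i\leq C\ell_i^{\frac{n-2}2}d_{x_i}^{2-n}$. If $j=0$, we get the bound $CI_{ij}\sup|\psi|$. If $j\geq1$, Lemma \ref{lem:err} shows that the shell $\{d_{x_j}\asymp\rho\}$ contributes at most
$$
C\ell_i^{\frac{n-2}2}\e_j^{1/2}\,\omega_j(\rho/\delta_j)\,\frac{\ell_j^{(n-2)/2}}{(\ell_j+\rho)^{n-2}}\min\Big\{1,\frac\rho{\dist(x_i,x_j)}\Big\}^{n-2}\leq C\e_j^{1/2}\,\omega_j(\rho/\delta_j)\,I_{ij}.
$$
The sum over dyadic $\rho$ is at most $C\e_j^{1/2}I_{ij}=o(I_{ij})$.
\end{proof}

\section{Blow-up analysis}\label{sec:blow}

Throughout this section, $u_\nu>0$ is a bounded sequence in $H^1(M)$ with
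\begin{equation}\label{PS}
\int_Mu_\nu^{p+1}=1,\qquad\mu_\nu\to\mu_\infty,\qquad\zeta_\nu:=\|J'_{\mu_\nu}(u_\nu)\|\to0.
\end{equation}
We pass to subsequences freely. We begin with the version of Struwe's decomposition \cite{St} that we need.

\begin{proposition}\label{prop:struwe}
There are a smooth critical point $u_\infty$ of $J_{\mu_\infty}$, either positive or identically zero, and $m\geq0$ concentrating sequences $U_i$, with fixed parameters $(\pi_i^*,\mu_\infty)$, such that $I_{ij}\to0$ for $i\neq j$ and $\|u_\nu-u_\infty-\sum_{i=1}^mU_i\|\to0$.
\end{proposition}

\begin{proof}
Let $u_\infty$ be the weak limit. It is a critical point, so it is smooth \cite{Ch}, and the maximum principle gives the alternative. Suppose that $U_1,\dots,U_m$ have been chosen, with $I_{ij}\to0$, in such a way that all $m$ profiles of $v_\nu=u_\nu-u_\infty-\sum U_i$ vanish. By \eqref{est:U}, the energy of $U_i$ outside $\{d_{x_i}\leq K\ell_i\}$ is uniformly small for large $K$. Hence $\langle u_\infty+\sum U_i,v_\nu\rangle\to0$. If $v_\nu\to0$ in $L^{p+1}(M)$, then \eqref{trace} gives $\langle u_\nu,v_\nu\rangle=J_{\mu_\nu}'(u_\nu)v_\nu+o(1)\to0$. So $\|v_\nu\|\to0$, and we stop.

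Otherwise, we use the following fact \cite{G}: a bounded sequence in $\dot H^1(\R^n)$ that does not tend to zero in $L^{p+1}$ has a subsequence with a nonzero weak limit after suitable translations and dilations. We apply it in finitely many charts, reflecting evenly across $\pa M$. This gives points $x_\nu$ and scales $\ell_\nu\to0$ at which $v_\nu$ has a nonzero weak limit. If $\dist(x_\nu,\pa M)/\ell_\nu$ is bounded, move $x_\nu$ to a nearest boundary point. If not, assume that this ratio tends to infinity. In both cases $\e_\nu=\ell_\nu/\delta_\nu\to0$.

Since the earlier profiles of $v_\nu$ vanish, the new interactions $I_{i,m+1}$ tend to zero. So the new limit is also the weak limit of the rescaled $u_\nu$. It is therefore a nonnegative solution of \eqref{eq:W}, that is, one of the functions $W$. Subtracting the corresponding test function lowers $\lim\|v_\nu\|^2$ by $a\int_\E|\nabla W|^2$. This positive number depends only on $\E$, $\mu_\infty$ and $c$, so the process ends.
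\end{proof}

\begin{convention}
Suppose that $M$ is conformal to the hemisphere and that some $U_i$ is centered on $\pa M$. Identify $M$ conformally with $\R^n_+\cup\{\infty\}$, keeping $x_i$ bounded, and pull back the metrics $u_\nu^{4/(n-2)}g_0$ by $z\mapsto x_i+\ell_iz$. This preserves $\|u_\nu\|$, $J_0(u_\nu)$, $\zeta_\nu$ and the volume, and it makes the weak limit nonzero. We then decompose the new sequence. Thus we may assume that, on the hemisphere, boundary bubbles occur only if $u_\infty>0$.
\end{convention}

Suppose that $u_\infty>0$. Let $\mathcal K$ be the finite-dimensional kernel of $J''_{\mu_\infty}(u_\infty)$, and let $\Pi$ be the $L^2$ projection onto it. We apply the analytic implicit function theorem in H\"older spaces. For $\xi=(\xi',\mu)\in\mathcal K\times\R$ near $\xi_\infty=(0,\mu_\infty)$, it gives $U_0=U_{0,\xi}>0$ and $\psi_\xi\in\mathcal K$, both analytic in $\xi$, such that
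$$
\Pi(U_0-u_\infty)=\xi',\qquad J_\mu'(U_0)\phi=\int_M\psi_\xi\phi\quad\text{for all }\phi.
$$
At $\xi_\infty$ they equal $u_\infty$ and $0$. If $u_\infty\equiv0$, we put $\mathcal K=\{0\}$ and $\psi_\xi=0$, and omit $U_0$ everywhere. In both cases
$$
\Phi(\xi)=J_\mu(U_{0,\xi})+\sum_{i=1}^mb_i(\mu)+\frac\mu{p+1}
$$
is analytic near $\xi_\infty$. Here $b_i$ is the action of the $i$-th model.

We keep $x_i$ and $\e_i$ fixed, take $\mu=\mu_\nu$, and write
$$
u=V+w,\qquad V=U_{0,\xi}+\sum_{i=1}^mU_i.
$$
We choose $\xi'$ and $\pi_1,\dots,\pi_m$ so that
\begin{equation}\label{orth}
\Pi w=0,\qquad\langle w,\pa_{\pi_i}U_i\rangle=0\quad(1\leq i\leq m).
\end{equation}
To see that this is possible, regard the left sides as functions of $(\xi',\pi)$. Near $(0,\pi^*)$ they converge uniformly to $-\xi'$ and to $a\int_\E\nabla(W_{\pi_i^*}-W_{\pi_i})\cdot\nabla\pa_{\pi_i}W_{\pi_i}$. The limit map has a nondegenerate zero at $(0,\pi^*)$. By degree theory, \eqref{orth} has solutions with $\xi_\nu\to\xi_\infty$ and $\pi_{i,\nu}\to\pi_i^*$. Then $\|w\|\to0$. Set
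$$
\Xi=I+\sum_{i=1}^m\Theta_i,
$$
which tends to zero. Writing $J=J_{\mu_\nu}$ and $\psi=\psi_{\xi_\nu}$, we deduce from Proposition \ref{prop:inter} that
\begin{equation}\label{lin}
J''(V)w+\psi+\sum_{i=1}^mJ'(U_i)=J'(u)+o(I^{1/2})+o(\|w\|)\qquad\text{in }H^1(M)^*.
\end{equation}

For a smooth function $f$ with compact support in $\E$, we call $U_if(y/\e_i)$ its \emph{$i$-th lift}. Such $f$ are dense in $H^1(\Omega)$. The lift is bounded in $H^1(M)$ and tends weakly to zero. Its $i$-th profile is $f$, and its other profiles vanish. At the $i$-th scale, $V$ and its trace converge locally to $W_i$ in all subcritical Lebesgue norms. Hence, if $v_\nu$ has $i$-th profile $f'$,
\begin{equation}\label{lift}
J''(V)\big(v_\nu,U_if(y/\e_i)\big)\to\cB_i(f',f).
\end{equation}

\begin{proposition}\label{prop:w}
We have $\|w\|+\|\psi\|\leq C(\zeta+\Xi^{1/2})$.
\end{proposition}

\begin{proof}
If not, divide \eqref{lin} by $\|w\|+\|\psi\|$ and use Proposition \ref{prop:one}(i). We obtain $\hat w$ satisfying \eqref{orth} and $\hat\psi\in\mathcal K$, with $\|\hat w\|+\|\hat\psi\|=1$ and $J''(V)\hat w+\hat\psi\to0$. The weak limits satisfy $J''_{\mu_\infty}(u_\infty)\hat w_\infty+\hat\psi_\infty=0$. Testing with $\hat\psi_\infty$ gives $\hat\psi_\infty=0$. Then $\hat w_\infty\in\mathcal K$, so $\hat w_\infty=0$ by \eqref{orth}.

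By \eqref{lift}, the $i$-th profile of $\hat w$ lies in $\ker\cB_i$. It vanishes by Lemma \ref{lem:ker} and \eqref{orth}. Now apply Rellich's theorem at each scale, and H\"older's inequality to the tails of the $U_i$. This gives $\int_MV^{p-1}\hat w^2+\int_{\pa M}V^{q-1}\hat w^2\to0$. Therefore $\|\hat w\|^2=J''(V)(\hat w,\hat w)+o(1)\to0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $J_0(u_\nu)\to\Phi(\xi_\infty)$ and, along a subsequence,
$$
J_0(u)\leq\Phi(\xi_\nu)+C\zeta^2-\theta\,\Xi.
$$
\end{proposition}

\begin{proof}
The volume constraint gives $J_0(u)=J(u)+\frac{\mu}{p+1}$. Taylor's formula gives
$$
J(u)=J(V)+\tfrac12J'(V)w+\tfrac12J'(u)w+o(\|w\|^2),
$$
and $J'(U_0)w=0$ by \eqref{orth}. By Propositions \ref{prop:one}(i), \ref{prop:inter} and \ref{prop:w}, we get $|J_0(u)-\Phi(\xi_\nu)|\leq C(\zeta^2+\Xi)$. This proves the first assertion. It also proves the second if $\Xi\leq C\zeta^2$ along a subsequence.

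So assume that $\zeta^2=o(\Xi)$. The same propositions give
\begin{equation}\label{sum}
J_0(u)-\Phi(\xi_\nu)\leq\sum_{i=1}^m\Big\{J(U_i)-b_i(\mu)+\tfrac12J'(U_i)w\Big\}-\theta I+o(\Xi).
\end{equation}
Let $f_{*i}$ and $\Lambda_i$ be given by Proposition \ref{prop:one}(ii). Let $t_i=\lim(\Theta_i/\Xi)^{1/2}$, and let $f_i$ be the $i$-th profile of $\Xi^{-1/2}w$. Test \eqref{lin} with $i$-th lifts, and use \eqref{fstar} and \eqref{lift}. We find $\cB_i(f_i-t_if_{*i},\cdot)=0$. By \eqref{fstar} again,
$$
\Xi^{-1}J'(U_i)w\to-t_i\cB_i(f_{*i},f_i)=-t_i^2\cB_i(f_{*i},f_{*i}).
$$
Hence the right side of \eqref{sum}, divided by $\Xi$, tends to
$$
\sum_it_i^2\Lambda_i-\theta\Big(1-\sum_it_i^2\Big).
$$
In the exceptional case of Proposition \ref{prop:one}, our convention ensures that $U_0$ is present. Then $\Theta_i\leq C\ell_i^{n-2}=o(I_{0i})$, so $t_i=0$. For all other indices $\Lambda_i<0$. The limit is therefore negative.
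\end{proof}

\begin{proposition}\label{prop:grad}
For every integer $N\geq2$, we have $|\nabla\Phi(\xi_\nu)|\leq C_N\big(\zeta+\Xi^{1-1/N}\big)$.
\end{proposition}

\begin{proof}
Let $\xi=(\xi',\mu)$ vary in a small fixed ball $\mathcal O$ around $\xi_\infty$. Let $V_\xi$ be the sum built from this $\xi$, with $x_i$, $\e_i$ and $\pi_{i,\nu}$ unchanged. Note that $\Xi$ does not depend on $\xi$. Put $\varphi_\xi=V_\xi/V$, so that $u\varphi_\xi=V_\xi+w\varphi_\xi$, and define
$$
F(\xi)=J_\mu(u\varphi_\xi)+\frac\mu{p+1}-\Phi(\xi)-\int_M\psi_\xi\,w\varphi_\xi .
$$
By \eqref{est:U} and \eqref{est:par}, we have $\varphi_\xi\asymp1$, $|\pa_\xi^l\varphi_\xi|\leq C_l$ and $|\nabla\pa_\xi^l\varphi_\xi|\leq C_l(1+\sum_id_{x_i}^{-1})$. By Hardy's inequality, multiplication by $\pa^l_\xi\varphi_\xi$ is uniformly bounded on $H^1(M)$. Thus $F$ is bounded in $C^N(\mathcal O)$, uniformly in $\nu$.

Next, expand $J_\mu$ around $V_\xi$. Propositions \ref{prop:one}(i) and \ref{prop:inter} give, uniformly on $\mathcal O$,
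$$
\Big|J_\mu(V_\xi)+\frac\mu{p+1}-\Phi(\xi)\Big|\leq C\,\Xi,\qquad\|J_\mu'(V_\xi)-\psi_\xi\|_{H^1(M)^*}\leq C\,\Xi^{1/2}.
$$
Hence $\sup_{\mathcal O}|F|\leq C(\Xi+\|w\|^2)\leq C(\Xi+\zeta^2)$. Interpolating between $C^0$ and $C^N$, we obtain
$$
|\nabla F(\xi_\nu)|\leq C_N(\Xi+\zeta^2)^{1-1/N}.
$$

Finally, we compute $\nabla F(\xi_\nu)$, using $\varphi_{\xi_\nu}=1$. The explicit dependence on $\mu$ in the first two terms contributes $(1-\int_Mu^{p+1})/(p+1)=0$. Also $\int_Mw\,\pa_\xi\psi_\xi=0$ by \eqref{orth}. What remains is
$$
\nabla F(\xi_\nu)=J'(u)(u\,\pa_\xi\varphi_\xi)-\nabla\Phi(\xi_\nu)-\int_M\psi\,w\,\pa_\xi\varphi_\xi=-\nabla\Phi(\xi_\nu)+O(\zeta+\Xi),
$$
by Proposition \ref{prop:w}. The estimate follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $u(t)$, $t\geq0$, be the solution from Section \ref{sec:prelim}, and let $\cE_\infty=\lim_{t\to\infty}\cE(t)$.

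\begin{proposition}\label{prop:loj}
Suppose that $t_\nu\to\infty$ and $Z(t_\nu)\to0$. Then there are $\gamma\in(0,1)$ and $C$ such that, along a subsequence, $\cE(t_\nu)-\cE_\infty\leq CZ(t_\nu)^{1+\gamma}$.
\end{proposition}

\begin{proof}
Put $u_\nu=u(t_\nu)$ and $\mu_\nu=\Rb_{g(t_\nu)}$. By \eqref{Jprime}, $\zeta_\nu\leq CZ(t_\nu)$, so a subsequence satisfies \eqref{PS}. \L ojasiewicz's inequality for analytic functions (see \cite{Si}) gives $\gamma\in(0,1)$ such that $|\Phi(\xi)-\Phi(\xi_\infty)|\leq C|\nabla\Phi(\xi)|^{1+\gamma}$ near $\xi_\infty$. Choose $N\geq2$ with $(1-1/N)(1+\gamma)>1$. By Propositions \ref{prop:upper} and \ref{prop:grad}, we have $\cE_\infty=\Phi(\xi_\infty)$ and
$$
\cE(t_\nu)-\cE_\infty\leq C\zeta^{1+\gamma}+C\,\Xi^{(1-1/N)(1+\gamma)}-\theta\,\Xi\leq C\zeta^{1+\gamma}
$$
for large $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that, for some $\gamma\in(0,1)$, the inequality $\cE(t)-\cE_\infty\leq Z(t)^{1+\gamma}$ holds for all large $t$. Otherwise there are $t_\nu\to\infty$ with $\cE(t_\nu)-\cE_\infty>Z(t_\nu)^{1+1/\nu}$. Then $Z(t_\nu)\to0$, and Proposition \ref{prop:loj} is violated.

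If $\cE$ reaches $\cE_\infty$ in finite time, the flow is stationary from then on. If not, \eqref{energy} and the claim give
$$
-\frac d{dt}(\cE-\cE_\infty)^{\frac\gamma{1+\gamma}}\geq\theta Z
$$
for large $t$. In either case $\int_0^\infty Z\,dt<\infty$, so $u(t)^q$ converges in $L^2(M)$. By Proposition \ref{prop:bounds}, $u(t)$ converges in $C^\infty(M)$ to a positive function. Since $Z$ is integrable, the limit metric has constant scalar curvature. Its boundary mean curvature is $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
As $\mu>0$, the half-space model is a spherical cap with the required curvatures. So we may assume that $M$ is not conformal to the hemisphere. We use the mountain pass criterion of Han and Li (\cite[Lemma 1.2]{HL1}; see also \cite[Sections 1 and 2]{CRS}). It states that $J_\mu$ has a smooth positive critical point, provided that $\max_{t\geq0}J_\mu(tv)<b(\mu)$ for some nonzero $v\geq0$ in $H^1(M)$. Here $b(\mu)$ is the action of the cap.

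Take a concentrating sequence centered at a boundary point, with $f_*$ and $\Lambda<0$ as in Proposition \ref{prop:one}. For a smooth $f$ with compact support in $\R^n_+$, let $v=U(1+\Theta^{1/2}f(y/\e))$. This function is positive for large $\nu$. By \eqref{fstar} and \eqref{lift},
$$
J_\mu(v)=b(\mu)+\Theta\big(\Lambda+\tfrac12\cB(f-f_*,f-f_*)+o(1)\big),\qquad J_\mu'(v)v=\Theta^{1/2}\big(\cB(f-f_*,1)+o(1)\big).
$$
The function $t^{-1}\frac d{dt}J_\mu(tv)$ is a concave quadratic polynomial in $t^{q-1}$, positive at $0$. It converges to the corresponding polynomial for $W$, which has a simple root at $1$. Hence $\max_tJ_\mu(tv)\leq J_\mu(v)+C(J'_\mu(v)v)^2$ for large $\nu$, with $C$ independent of $f$. Choosing $f$ close to $f_*$ in $H^1(\Omega)$, and then $\nu$ large, we obtain $\max_tJ_\mu(tv)<b(\mu)$.
\end{proof}

\appendix
\section{The second variation on geodesic balls}\label{app:A}

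Here we prove Proposition \ref{prop:stab}. Let $\mathbb M\supset\Omega$ be the simply connected space form of curvature $\kappa$. Denoting the second fundamental form by $\mathrm{II}$, we have the classical formula (see \cite[Proposition 2.1]{ABL})
\begin{equation}\label{first}
\begin{aligned}
\cS_\mu'(g)h={}&-\frac12\int_\Omega\Big\langle\operatorname{Ric}-\frac R2g+\frac{(n-1)(n-2)}2\kappa g,\,h\Big\rangle dv_g\\
&-\frac12\int_{\pa\Omega}\big\langle\mathrm{II}-Hg+(n-2)\lambda g,\,h|_{T\pa\Omega}\big\rangle d\sigma_g .
\end{aligned}
\end{equation}
It vanishes at $\bar g$. From now on everything refers to $\bar g$, and we abbreviate $\cS''(h,h)$ to $\cS''(h)$.

In a foliated collar of $\pa\Omega$, the Gauss and Riccati equations turn $\int R+2\int H$ into the integral of $R_{\rm leaf}+H^2-|\mathrm{II}|^2$. After an integration by parts along the leaves, this is quadratic in the first derivatives of the metric. So $\cS''$ is bounded on $H^1$. The Hessians on $\mathbb M$ and on the closure $\Omega'$ of $\mathbb M\setminus\Omega$, the latter with $-\lambda$ in place of $\lambda$, are first defined for compactly supported tensors. They extend to $H^1$ in the same way. The boundary terms cancel, so
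\begin{equation}\label{add}
\cS''_{\mathbb M}(h)=\cS''_\Omega(h)+\cS''_{\Omega'}(h)\qquad\text{for }h\in H^1(\mathbb M).
\end{equation}

Let $T$ be trace-free and divergence-free. Then the first tensor in \eqref{first} has linearization $\frac12(-\Delta T+2\kappa T)$. If also $T(\pa_r,\cdot)=0$, the second has linearization $\frac12\nabla_{\pa_r}T$. Thus
\begin{equation}\label{TT}
\cS''(T)=-\frac14\int\big(|\nabla T|^2+2\kappa|T|^2\big)
\end{equation}
holds on $\mathbb M$, and it holds on $\Omega$ when $T(\pa_r,\cdot)=0$. The next lemma is the classical stability of space forms; compare \cite{K}.

\begin{lemma}\label{lem:york}
Let $h\in H^1(\mathbb M)$ have compact support. There are $f,T\in H^1(\mathbb M)$ and $X\in H^2_{loc}$, with $T$ trace-free, such that $h+f\bar g=T+\cL_X\bar g$ and, for every bounded ball $B$,
$$
\cS''_{\mathbb M}(h+f\bar g)\leq-\theta_B\|T\|^2_{H^1(B)}.
$$
Moreover $e_{h+f\bar g}=0$ on $\mathbb M$. If $h$ has zero average under the rotations about a point, so has $f$.
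\end{lemma}

\begin{proof}
Choose $X$ to minimize $\|\mathring h-\cD X\|_{L^2}$. If $\kappa>0$, this is possible by ellipticity. If $\kappa\leq0$, we work in the completion of $C_c^\infty$ with respect to
$\frac12\int|\cD X|^2=\int(|\nabla X|^2+\frac{n-2}n(\Div X)^2-(n-1)\kappa|X|^2)$.
Elliptic regularity gives $\nabla X\in H^1(\mathbb M)$. The tensor $T=\mathring h-\cD X$ is trace-free and divergence-free, and $f$ is determined by taking traces. The construction can be made equivariant. Since $\cL_X\bar g$ lies in the kernel of $\cS''_{\mathbb M}$, we have $\cS''_{\mathbb M}(h+f\bar g)=\cS''_{\mathbb M}(T)$ and $e_{h+f\bar g}=e_T=0$.

If $\kappa\geq0$, the estimate follows from \eqref{TT}, together with Hardy's inequality when $\kappa=0$. If $\kappa<0$, integration by parts gives $\int\nabla_aT_{bl}\nabla_bT_{al}=-n\kappa\int|T|^2$. Hence $n|\kappa|\int|T|^2\leq\int|\nabla T|^2$, and the estimate follows because $n>2$.
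\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
If $\Omega$ is a sphere, Lemma \ref{lem:york} is the assertion. So let $\Omega$ be a ball, identified conformally and $O(n)$-equivariantly with $\{|x|\leq1\}\subset\R^n$. By density, we may assume that $h$, as a field of endomorphisms, is polynomial in $x$.

The irreducible representations of $O(n)$ that occur in trace-free divergence-free tensors on $S^{n-1}$ occur neither in functions nor in vector fields on $S^{n-1}$ (see \cite{RO}). Write $h=h_0+h_1+h_2$, where $h_0$ is the $O(n)$-average of $h$ and $h_2$ is its component in those representations. The three pieces are orthogonal for the invariant form $\cQ$, so it is enough to treat each of them separately.

\emph{The piece $h_0$.} It has the form $f_1(|x|^2)\,x\otimes x+f_2(|x|^2)\,\mathrm{Id}$. Take $X=F(|x|^2)x$ with $4F'=f_1$ and $F(1)=0$. This shows that $h_0\in\cT$, and both sides of the inequality vanish.

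\emph{The piece $h_2$.} Every equivariant linear map from tensors to functions or vector fields annihilates $h_2$. So $h_2$ is trace-free and divergence-free, $h_2(\pa_r,\cdot)=0$, and $e_{h_2}=0$. Hence $\cQ(h_2)$ is given by \eqref{TT}. For $v\perp\pa_r$ we have $(\nabla_vh_2)(\pa_r,\cdot)=-\frac{s'}sh_2(v,\cdot)$. Therefore
$$
|\nabla h_2|^2+2\kappa|h_2|^2\geq2\Big(\frac{s'^2}{s^2}+\kappa\Big)|h_2|^2=\frac2{s^2}|h_2|^2.
$$
So $-\cQ(h_2)$ controls the square of the $L^2$ norm of $h_2$. By \eqref{TT} it then controls that of the $H^1$ norm.

\emph{The piece $h_1$.} Its restriction to $T\pa\Omega$ has no trace-free divergence-free component. It is therefore the sum of a Lie derivative and a pointwise multiple of the boundary metric. The components $h_1(\pa_r,\cdot)$ on $\pa\Omega$ can be matched by prescribing the normal derivative of a vector field. After subtracting a smooth element of $\cT$ with zero average, we may thus assume that $h_1$ vanishes on $\pa\Omega$. Extend it by zero to $\mathbb M$, and take $f$, $T$, $X$ from Lemma \ref{lem:york}.

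The function $f$ has zero spherical means, and $f_{h_1}$ can be chosen with the same property. By Lemma \ref{lem:ker}, $\cQ(h_1)\leq\cS''_\Omega(h_1+f\bar g)$. On the other side, $\cS''_{\Omega'}(f\bar g)$ is a positive multiple of
$$
\int_{\Omega'}(|\nabla f|^2-n\kappa f^2)+\lambda\int_{\pa\Omega}f^2 .
$$
If $\kappa\leq0$, this is nonnegative because $\lambda>0$. If $\kappa>0$, it is nonnegative by Lemma \ref{lem:ker} applied to the ball $\Omega'$. Fix a slightly larger concentric ball $B\supset\Omega$. By \eqref{add},
$$
\cQ(h_1)\leq\cS''_{\mathbb M}(h_1+f\bar g)\leq-\theta\|T\|^2_{H^1(B)}.
$$

It remains to correct $X$, which need not be tangent to $\pa\Omega$. On $B\setminus\Omega$ we have $\cD X=-T$. By \eqref{korn} there is a conformal Killing field $K$ on $B$ with $\|X-K\|_{H^2(B\setminus\Omega)}\leq C\|T\|_{H^1(B)}$. Extend $(X-K)|_{B\setminus\Omega}$ to a field $Y\in H^2(B)$ obeying the same bound. Then $X-K-Y$ vanishes on $\pa\Omega$, and on $\Omega$
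$$
h_1-(T+\cL_Y\bar g)=\cL_{X-K-Y}\bar g+\cL_K\bar g-f\bar g\in\cT.
$$
Hence $\dist_{H^1}(h_1,\cT)\leq C\|T\|_{H^1(B)}$, which completes the proof.
\end{proof}

\section{Expansion of the Green function}\label{app:B}

The Neumann Green function $\Gamma$ of $-a\Delta+R_{g_0}$ satisfies the standard bounds $\Gamma(x,\cdot)\asymp d_x^{2-n}$ and $|\nabla\Gamma(x,\cdot)|\leq Cd_x^{1-n}$, uniformly in $x\in M$; see \cite[Appendix B]{AS} for its construction and leading term. By conformal covariance and scaling, the Green function of the pair $(L_{g_x},B_{g_x})$ from the proof of Lemma \ref{lem:err} satisfies the same bounds in terms of $g_x$. The constants do not depend on $x$.

We now prove \eqref{est:k}. Taylor's formula gives $|\pa^lh|\leq C_lA(|y|)|y|^{-l}$. Hence, away from the origin,
$$
|L_{g_x}(\chi|y|^{2-n})|\leq CA(|y|)|y|^{-n},\qquad|B_{g_x}(\chi|y|^{2-n})|\leq CA(|y|)|y|^{1-n},
$$
with the corresponding bounds for derivatives. These errors are integrable and supported in $\{|y|\leq2\}$, and $\chi|y|^{2-n}-G$ is their Green potential. For $0<j<n-2$,
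$$
\int_\E|y-y'|^{2-n}|y'|^{j-n}dy'+\int_{\pa\E}|y-y'|^{2-n}|y'|^{j+1-n}dy'\leq C|y|^{j+2-n}.
$$
All exponents occurring in $A$ lie in this range. So $\big||y|^{n-2}G-1\big|\leq CA(|y|)$ in the chart. Schauder estimates on dyadic shells then give $|\pa^l(|y|^{n-2}G-1)|\leq C_lA(|y|)|y|^{-l}$ for $|y|\leq1$. Since
$$
g_e+k=(|y|^{n-2}G)^{\frac4{n-2}}\exp(h),
$$
the first estimate in \eqref{est:k} follows. The same identity gives $\mathring k=\mathring h+O(A^2)$. As $\mathring h=\cH+O(|y|^{d+1})$, the second estimate follows too.

\begin{thebibliography}{99}\small

\bibitem{Al} N. D. Alikakos, \emph{$L^p$ bounds of solutions of reaction-diffusion equations}, Comm. Partial Differential Equations 4 (1979).

\bibitem{A} S. Almaraz, \emph{Convergence of scalar-flat metrics on manifolds with boundary under a Yamabe-type flow}, J. Differential Equations 259 (2015).

\bibitem{ABL} S. Almaraz, E. Barbosa and L. L. de Lima, \emph{A positive mass theorem for asymptotically flat manifolds with a non-compact boundary}, Comm. Anal. Geom. 24 (2016).

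\bibitem{AS} S. Almaraz and L. Sun, \emph{Convergence of the Yamabe flow on manifolds with minimal boundary}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 20 (2020); arXiv:1604.06789.

\bibitem{Ba} A. Bahri, \emph{Critical points at infinity in some variational problems}, Longman, 1989.

\bibitem{B02} S. Brendle, \emph{A generalization of the Yamabe flow for manifolds with boundary}, Asian J. Math. 6 (2002).

\bibitem{B05} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005).

\bibitem{B07} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007).

\bibitem{BC} S. Brendle and S. Chen, \emph{An existence theorem for the Yamabe problem on manifolds with boundary}, J. Eur. Math. Soc. 16 (2014).

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

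\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CHS} X. Chen, P. T. Ho and L. Sun, \emph{Prescribed scalar curvature plus mean curvature flows in compact manifolds with boundary of negative conformal invariant}, Ann. Global Anal. Geom. 53 (2018).

\bibitem{CRS} X. Chen, Y. Ruan and L. Sun, \emph{The Han-Li conjecture in constant scalar curvature and constant boundary mean curvature problem on compact manifolds}, Adv. Math. 358 (2019).

\bibitem{CS} X. Chen and L. Sun, \emph{Existence of conformal metrics with constant scalar curvature and constant boundary mean curvature on compact manifolds}, Commun. Contemp. Math. 21 (2019).

\bibitem{Ch} P. Cherrier, \emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes}, J. Funct. Anal. 57 (1984).

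\bibitem{CSF} M. Chipot, I. Shafrir and M. Fila, \emph{On the solutions to some elliptic equations with nonlinear Neumann boundary conditions}, Adv. Differential Equations 1 (1996).

\bibitem{D} S. Dain, \emph{Generalized Korn's inequality and conformal Killing vectors}, Calc. Var. Partial Differential Equations 25 (2006).

\bibitem{E} J. Escobar, \emph{The Yamabe problem on manifolds with boundary}, J. Differential Geom. 35 (1992).

\bibitem{G} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).

\bibitem{GKMW1} L. Gong, S. Kim, M. Musso and J. Wei, \emph{On critical dimensions for compactness in the boundary Yamabe problem, I}, arXiv:2609.39945.

\bibitem{GKMW2} L. Gong, S. Kim, M. Musso and J. Wei, \emph{On critical dimensions for compactness in the boundary Yamabe problem, II}, arXiv:2610.10485.

\bibitem{HL1} Z.-C. Han and Y. Y. Li, \emph{The Yamabe problem on manifolds with boundary: existence and compactness results}, Duke Math. J. 99 (1999).

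\bibitem{HL2} Z.-C. Han and Y. Y. Li, \emph{The existence of conformal metrics with constant scalar curvature and constant boundary mean curvature}, Comm. Anal. Geom. 8 (2000).

\bibitem{JXZ} T. Jin, J. Xiong and N. Zhou, \emph{\L ojasiewicz--Simon inequalities near bubbling configurations for the Yamabe functional on bounded domains}, arXiv:2608.30173.

\bibitem{KWW} M. Khuri, J. Wang and J. Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.

\bibitem{K} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem{LP} J. Lee and T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).

\bibitem{LZ} Y. Y. Li and M. Zhu, \emph{Uniqueness theorems through the method of moving spheres}, Duke Math. J. 80 (1995).

\bibitem{L} G. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

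\bibitem{Ma} F. Marques, \emph{Existence results for the Yamabe problem on manifolds with boundary}, Indiana Univ. Math. J. 54 (2005).

\bibitem{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem{RO} M. Rubin and C. Ord\'o\~nez, \emph{Eigenvalues and degeneracies for $n$-dimensional tensor spherical harmonics}, J. Math. Phys. 25 (1984).

\bibitem{S} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).

\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

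\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).

\bibitem{W} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

\end{thebibliography}

\end{document}
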